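\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assum}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bF}{\mathbf{F}}
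\newcommand{\bw}{\mathbf{w}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{$W$-algebra tensor categories at all non-critical levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B69, 17B67, 18M15, 81R10}

\begin{document}

\begin{abstract}
We show that for every simple Lie algebra $\fg$, every nilpotent element $f$, and every non-critical level $k$, the $C_1$-cofinite modules for the simple affine $W$-algebra $\cW_k(\fg,f)$ form a locally finite abelian rigid braided tensor category. The same holds for simple affine vertex operator superalgebras, simple minimal $W$-superalgebras, and simple quotients of the two-parameter $W_\infty$-algebra. These results follow from a necessary and sufficient condition. If $V$ is a simple self-contragredient vertex operator superalgebra of CFT type and of subexponential growth, then its $C_1$-cofinite modules form such a category exactly when each \emph{simple} $C_1$-cofinite module has a $C_1$-cofinite contragredient. The proof uses a general inequality: the normalized character of any non-zero $V$-module is at least that of $V$ on the interval $0<q<1$.
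\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The fusion of fields in a two-dimensional conformal field theory is described by the tensor product of modules for a vertex operator (super)algebra (VOA). For a strongly rational VOA, Huang proved that this product gives a modular tensor category \cite{H2}, and the semisimplicity hypothesis was recently removed in \cite{Mc}. Both theorems need $C_2$-cofiniteness, which fails for most of the VOAs that occur in representation theory and physics. For these, the natural objects are the $C_1$-cofinite modules introduced by Nahm \cite{Na}. One expects the category $\cC_1(V)$ of such modules to be a rigid abelian braided tensor category for a wide class of simple self-contragredient VOAs $V$.

The main family of examples consists of the simple affine $W$-algebras $\cW_k(\fg,f)$ \cite{KRW}. They depend on a simple Lie algebra $\fg$, a nilpotent element $f\in\fg$, and a level $k\neq-h^\vee$, and we give them the conformal vector of the Dynkin grading. This family contains the simple affine and Virasoro VOAs. Its members typically have infinitely many simple $C_1$-cofinite modules, and at rational levels they often have non-semisimple ones. We confirm the expectation for the whole family.

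\begin{theorem}[Theorems \ref{thm:W} and \ref{thm:super}]\label{intro:W}
Let $V$ be one of the following:
\begin{enumerate}
\item the simple $W$-algebra $\cW_k(\fg,f)$, for any simple Lie algebra $\fg$, any nilpotent $f\in\fg$, and any $k\neq-h^\vee$;
\item the simple affine VOA or a simple minimal $W$-superalgebra of a basic classical simple Lie superalgebra, at any level $k\neq-h^\vee$;
\item the simple quotient of Linshaw's $W_\infty$-algebra $\cW(c,\lambda)$, for any $c,\lambda\in\CC$.
\end{enumerate}
Then $\cC_1(V)$ is a locally finite abelian rigid braided tensor category, with the tensor structure of Huang--Lepowsky--Zhang and with duals given by contragredient modules.
\end{theorem}

The obstacle to such a result has been closure under contragredients. Huang \cite{H3} showed that the $C_1$-cofinite modules for any vertex operator algebra form a braided monoidal category, but this does not make the category abelian or provide duals. Creutzig, McRae, Orosz Hunziker, and Yang \cite[Theorem 1.1]{CMOY}, building on \cite{CJORY,CY}, showed that $\cC_1(V)$ is an abelian braided tensor category, also for superalgebras, if it is closed under contragredients. Under the same hypothesis, rigidity for simple self-contragredient $V$ was proved in \cite{Mc}.

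Closure under contragredients is usually verified through the two conditions of \cite[Theorem 1.1]{CMOY}. The first is that simple $C_1$-cofinite modules have $C_1$-cofinite contragredients. The second is that every $C_1$-cofinite module has finite length and $C_1$-cofinite composition factors. The second is the hard one. For the Virasoro algebra \cite{CJORY} and the $N=1$ super Virasoro algebra \cite{CMOY}, it was proved using the complete submodule structure of Verma modules, which is not available for a general $W$-algebra. Our main theorem shows that the first condition implies the second.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $V=\bigoplus_{n\in\frac12\NN}V_{(n)}$ be a simple self-contragredient vertex operator superalgebra with $V_{(0)}=\CC\vac$, such that $\sum_n\dim V_{(n)}q^n$ converges for $0<q<1$. The following are equivalent:
\begin{enumerate}
\item The contragredient of every simple $C_1$-cofinite $V$-module is $C_1$-cofinite.
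\item $\cC_1(V)$ is closed under contragredients and submodules.
\item The tensor product of \cite{HLZ} makes $\cC_1(V)$ a locally finite abelian rigid braided tensor category.
\end{enumerate}
\end{theorem}

The convergence hypothesis holds whenever $V$ is strongly finitely generated. Condition (1) can often be checked in the Zhu algebra without knowing which simple modules are $C_1$-cofinite: it is enough that the contragredient of each simple module be a twist of that module by an automorphism. For $\cW_k(\fg,f)$ we deduce this from theorems of Duflo \cite{Du} and Losev \cite{Lo1,Lo2}.

In place of information about Verma modules, the proof of Theorem \ref{intro:main} uses the following inequality.

\begin{theorem}[Theorem \ref{thm:lower}]\label{intro:lower}
Let $V$ be as above, and let $M=\bigoplus_{n\in\frac12\NN}M(n)$ be a $\frac12\NN$-graded weak $V$-module with $M(0)\neq0$ and $\dim M(n)<\infty$. Then
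\[
\sum_n\dim M(n)\,q^n\ \geq\ \sum_n\dim V_{(n)}\,q^n\qquad\text{for }0<q<1.
\]
\end{theorem}

In particular, quantum dimensions in the sense of Dong, Jiao, and Xu are at least $1$ whenever they exist. For strongly rational VOAs with positive conformal weights, this was proved in \cite{DJX} using modular invariance. We use Theorem \ref{intro:lower} in the way that Bernstein's inequality is used for holonomic $D$-modules \cite{Be}, to control composition factors by growth.

The rest of the argument runs as follows. If $W$ is $C_1$-cofinite and $W'$ is not, then $W$ has a non-zero submodule $U$ on which all conformal blocks of $C_1$-cofinite modules vanish. On the other hand, we show that $U$ survives in the tensor product of $W$ with any simple $C_1$-cofinite module. Comparing these facts, we find that spaces of conformal blocks with $r$ copies of $W$ grow factorially in $r$, whereas $C_1$-cofiniteness allows only exponential growth. The idea of playing factorial against exponential growth is due to Etingof and Penneys \cite{EP}, and it was extended to non-semisimple categories in \cite{Mc}. There it shows that a candidate dual which already lies in the category is a dual. Here it shows that the candidate lies in the category. We also use spanning set arguments of Nahm \cite{Na} and Gaberdiel--Kausch \cite{GK}, and an algebraic form of Huang's proof \cite{H1} that correlation functions have regular singularities.

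Several cases of Theorem \ref{intro:W} were known. These include the $C_2$-cofinite vertex operator algebras, the simple Virasoro and $N=1$ algebras, and the affine VOAs of simple Lie algebras with $k+h^\vee\notin\mathbb{Q}_{\geq0}$; see \cite{KL,CJORY,CMOY,Mc}. The remaining non-critical levels for affine Lie algebras are announced in \cite{Mc}. Various affine superalgebras and levels are treated in \cite{CY,CMY,LW}, and Creutzig, Dhillon, and Nakatsuka \cite{CDN} studied the Kazhdan--Lusztig categories of simply-laced $W$-algebras at irrational levels. For the simple $N=1$ algebras, whose simple modules are self-contragredient, Theorem \ref{intro:main} gives the tensor categories of \cite{CMOY} without embedding diagrams.

We end with some questions left open here. We do not know whether condition (1) of Theorem \ref{intro:main} always holds. For general $W$-superalgebras, our method of checking it would need a super analogue of Losev's theorem. We also do not compute fusion rules. Now that the categories $\cC_1(\cW_k(\fg,f))$ are known to be abelian and rigid, it is natural to compare them with categories of quantum group modules at roots of unity.

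\section{Preliminaries}

In this section we fix conventions and collect the facts about coinvariants and intertwining operators that we need.

\subsection{Vertex operator superalgebras and \texorpdfstring{$C_1$}{C1}-cofinite modules}

We use the definitions of \cite[Section 2]{CMOY}, and we assume no relation between parity and conformal weight. Homomorphisms and intertwining operators are even, and submodules are subsuperspaces. Vectors in formulas are taken to be homogeneous, and $\pm$ denotes a sign depending only on parities. We write $Y(a,z)=\sum_ja_jz^{-j-1}$.

\begin{assum}\label{assum}
In Sections 2--4, $V=\bigoplus_{n\in\frac12\NN}V_{(n)}$ is a simple vertex operator superalgebra such that $V_{(0)}=\CC\vac$, $V\cong V'$, and $\sum_n\dim V_{(n)}q^n<\infty$ for $0<q<1$.
\end{assum}

A \emph{module} is a grading-restricted generalized $V$-module whose conformal weights lie in finitely many cosets of $\frac12\ZZ$. The last condition holds for finitely generated modules and passes to subquotients and contragredients. If $h_1,\dots,h_s$ are the lowest weights of $M$ in these cosets, we put $M(n)=\bigoplus_iM_{[h_i+n]}$ for $n\in\frac12\NN$ and say that its elements have \emph{degree} $n$. The mode $a_j$ raises degree by $\wt a-j-1$. Set
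\[
M(\leq n)=\bigoplus_{m\leq n}M(m),\qquad \overline M=\prod_nM(n),\qquad\chi_M(q)=\sum_n\dim M(n)\,q^n.
\]
The contragredient $M'$ is the graded dual of $M$, with
\begin{equation}\label{eqn:contra}
\langle Y(a,z)\beta,w\rangle=(-1)^{|a||\beta|}\langle\beta,Y(e^{zL_1}(e^{\pi i}z^{-2})^{L_0}a,z^{-1})w\rangle.
\end{equation}
Its submodules are the subsuperspaces stable under the transposes $\beta\mapsto\beta\circ a_j$. If $a$ is quasi-primary of weight $\Delta$, then $a_j\beta$ is a non-zero multiple of $\beta\circ a_{2\Delta-2-j}$. We write $(\cdot,\cdot)$ for the non-degenerate invariant form on $V$ with $(\vac,\vac)=1$.

Let $V_+=\bigoplus_{n>0}V_{(n)}$, and let $C_1(W)$ be the span of the vectors $a_{-1}w$ for $a\in V_+$, $w\in W$. We put
\[
\nu(W)=\dim W/C_1(W)
\]
and fix a graded complement $F_W$ to $C_1(W)$. The module $W$ is \emph{$C_1$-cofinite} if $\nu(W)<\infty$. Such modules are finitely generated, and the category $\cC_1(V)$ that they form is closed under quotients and extensions.

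\begin{lemma}\label{lem:qp}
$C_1(W)$ is spanned by the vectors $a_{-k}w$ with $k\geq1$ and $a\in V_+$ quasi-primary.
\end{lemma}
\begin{proof}
We have $L_1V_{(1)}=0$, since $(L_1a,\vac)=(a,L_{-1}\vac)=0$. The non-zero eigenvalues of $L_{-1}L_1$ on $V_{(n)}$ are eigenvalues of $L_1L_{-1}$ on $V_{(n-1)}$. So by induction, $L_1L_{-1}=L_{-1}L_1+2n$ has positive eigenvalues on $V_{(n)}$ for $n>0$, and $V_{(n+1)}=(\ker L_1\cap V_{(n+1)})\oplus L_{-1}V_{(n)}$. Thus $V_+$ is spanned by $L_{-1}$-derivatives of its quasi-primary vectors, and the $L_{-1}$-derivative property gives the claim.
\end{proof}

\subsection{Coinvariants on the projective line}

Let $W_1,\dots,W_r,Z$ be modules, where $r\geq1$, and put $\bW=W_1\otimes\cdots\otimes W_r$. Let $x=(x_1,\dots,x_r)$ be distinct elements of a field $K\supset\CC$. A function $g\in K[z,(z-x_1)^{-1},\dots,(z-x_r)^{-1}]$ has Laurent expansions $\sum_jg_{ij}(z-x_i)^j$ at $x_i$ and $\sum_{j\leq\deg g}g_{\infty j}z^j$ at $\infty$, where $\deg g$ is the order of its pole at $\infty$. For $a\in V$, put
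\[
a[g]_{x_i}=\sum_jg_{ij}a_j,\qquad a[g]_\infty=\sum_jg_{\infty j}a_j,\qquad a[g]=\sum_{i=1}^ra[g]_{x_i}.
\]
Here $a[g]_{x_i}$ acts on the $i$th factor of $K\otimes\bW$, with the Koszul sign. The space of \emph{coinvariants} $\cN_x(\bW;Z)$ is the quotient of $K\otimes Z'\otimes\bW$ by the relations
\begin{equation}\label{eqn:ward}
[(\beta\circ a[g]_\infty)\otimes\bw]=[\beta\otimes a[g]\bw].
\end{equation}
It is right exact in $Z'$. It suffices to impose \eqref{eqn:ward} for $g=z^m$ and $g=(z-x_i)^{-m}$, $m\geq0$. For indeterminates $x_i$, these relations define a module $\cN_R(\bW;Z)$ over $R=\CC[x_i,(x_i-x_j)^{-1}]$, from which every $\cN_x(\bW;Z)$ is obtained by base change.

The next two lemmas use Nahm's reduction \cite{Na}. In both, the $W_i$ are $C_1$-cofinite and $\bF=F_{W_1}\otimes\cdots\otimes F_{W_r}$.

\begin{lemma}\label{lem:fg}
Let $E\subset Z'$ be a graded subspace that generates $Z'$ and satisfies $E\circ a_j\subset E$ for $a\in V_+$, $j<0$. Then $\cN_R(\bW;Z)$ is spanned over $R$ by $E\otimes\bF$. In particular, it is finitely generated if $Z'$ is, and it has at most $\prod_i\nu(W_i)$ generators if $Z$ is simple.
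\end{lemma}
\begin{proof}
Given $\beta$, $a$, and $j$, choose $g\in R[(z-x_1)^{\pm1}]$ with $\deg(g-z^j)$ sufficiently negative. Then $\beta\circ a_j=\beta\circ a[g]_\infty$, so $E\otimes\bW$ spans by \eqref{eqn:ward}. Now let $\beta\in E$, and suppose the $i$th factor of $\bw$ is $a_{-1}w$ with $a\in V_+$. Relation \eqref{eqn:ward} for $g=(z-x_i)^{-1}$ expresses $[\beta\otimes\bw]$ in terms of classes $[\beta_1\otimes\bw_1]$ with $\beta_1\in E$ and $\bw_1$ of smaller total degree. The first claim follows by induction. For the others, take $E=Z'(\leq n)$ for large $n$, or a line in $Z'(0)$.
\end{proof}

\begin{lemma}\label{lem:nahm}
Let $x_1,\dots,x_r\in\CC$ be distinct, and put $\cN=\cN_x(\bW;Z)$.
\begin{enumerate}
\item If $Z$ is simple and $\cN\neq0$, then $Z$ is $C_1$-cofinite.
\item Suppose $Z'$ is $C_1$-cofinite. Let $U_i$ be the set of $w\in W_i$ such that every tensor with $w$ as its $W_i$-factor vanishes in $\cN$. Then $U_i$ is a submodule, and $(W_i/U_i)'$ is $C_1$-cofinite.
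\end{enumerate}
\end{lemma}
\begin{proof}
In both cases $\dim\cN<\infty$ by Lemma \ref{lem:fg}.

(1) The vectors $\beta$ with $[\beta\otimes\bW]=0$ form a proper submodule of $Z'$, which is therefore zero. If $\beta$ annihilates $C_1(Z)$, then $\beta\circ a_j=0$ for $a\in V_+$ and $j<0$, so the induction in Lemma \ref{lem:fg} gives $[\beta\otimes\bW]=[\beta\otimes\bF]$. Hence $C_1(Z)^\perp$ embeds in $\Hom_\CC(\bF,\cN)$.

(2) Taking $g=(z-x_i)^j$ in \eqref{eqn:ward} shows that $U_i$ is a submodule. Put $M=W_i/U_i$, and let $w\in M$ annihilate $C_1(M')$. Then $a_jw=0$ whenever $a$ is quasi-primary of weight $\Delta>0$ and $j\geq2\Delta-1$. So $a[g]_{x_i}w=0$ for
\[
g=(z-x_i)^{2\Delta-1}(z-x_l)^{-k}\quad(l\neq i)\qquad\text{and}\qquad g=(z-x_i)^{2\Delta-2+k},
\]
where $k\geq1$. The first function acts on $W_l$, and the second on $Z'$, as a non-zero multiple of $a_{-k}$ plus terms of lower degree. On all remaining factors they raise degree by at most $\Delta-1$. By Lemma \ref{lem:qp} and induction on total degree, every class with $w$ in the $i$th place is a combination of such classes whose other factors lie in $F_{Z'}\otimes\bigotimes_{l\neq i}F_{W_l}$. Hence $C_1(M')^\perp\subset M$ embeds in $\Hom_\CC(F_{Z'}\otimes\bigotimes_{l\neq i}F_{W_l},\cN)$.
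\end{proof}

\subsection{Intertwining operators and tensor categories}

Intertwining operators may be logarithmic. One of type $\binom{T}{W\,N}$ is \emph{surjective} if its coefficients span $T$. We use the following results in the form given for superalgebras in \cite[Section 2.5]{CMOY}.

\begin{theorem}\label{thm:quoted}
\begin{enumerate}
\item \textup{(\cite{Mi})} The tensor product of $C_1$-cofinite modules exists, and it satisfies $\nu(W_1\boxtimes W_2)\leq\nu(W_1)\nu(W_2)$.
\item \textup{(\cite[Parts III and IV]{HLZ})} The functionals in $(W_1\otimes W_2)^*$ that satisfy the $P(1)$-compatibility condition form a weak $V$-module. If $H$ is a grading-restricted generalized submodule of it, then the induced map $W_1\otimes W_2\to\overline{H'}$ equals $\cY(\cdot,1)\cdot$ for an intertwining operator $\cY$ of type $\binom{H'}{W_1\,W_2}$.
\item \textup{(\cite[Theorem 1.1]{CMOY})} If $\cC_1(V)$ is closed under contragredients, then it is abelian and has the braided tensor category structure of \cite{HLZ}.
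\end{enumerate}
\end{theorem}

For $\cY$ of type $\binom{T}{W\,N}$ and $g\in\CC[y^{\pm1},z^{\pm1},(z-y)^{-1}]$, the Jacobi identity reads
\begin{equation}\label{eqn:jacobi}
\langle\beta\circ a[g]_\infty,\cY(w,y)v\rangle=\langle\beta,\cY(a[g]_yw,y)v\rangle\pm\langle\beta,\cY(w,y)a[g]_0v\rangle.
\end{equation}
We will compose $\cY$ with functionals on coinvariants, using formal series only. Order $\CC$ lexicographically by real and imaginary parts. Given $K$, let $\KK$ be the field of Hahn series $\sum_{h\in\CC}c_hy^{-h}$ with $c_h\in K(\log y)$ and well-ordered support. It contains $K(y)$ through expansion in $y^{-1}$. The kernel of $\partial_y$ on $\KK$ is $K$, because $c'=hc$ has no non-zero rational solution when $h\neq0$.

\begin{lemma}\label{lem:sew}
Let $N$ be simple, let $\cY$ have type $\binom{T}{W\,N}$, and let $\lambda$ be a $K$-linear functional on $\cN_x(\bW;N)$. Define $\lambda_n(\bw)\in K\otimes N(n)$ by $\langle\gamma,\lambda_n(\bw)\rangle=\lambda[\gamma\otimes\bw]$ for $\gamma\in N(n)^*$. Then
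\[
(\cY*\lambda)[\beta\otimes w\otimes\bw]=\sum_n\langle\beta,\cY(w,y)\lambda_n(\bw)\rangle
\]
defines a $K(y)$-linear map $\cN_{(y,x)}(W\otimes\bW;T)\to\KK$. For homogeneous $\beta$ and $w$, different summands involve different powers of $y$.
\end{lemma}
\begin{proof}
The $n$th summand lies in $y^{h-n}K[\log y]$ with $h$ independent of $n$. It remains to check \eqref{eqn:ward}. We know that $a[g]_\infty\sum_n\lambda_n(\bw)=\sum_n\lambda_n(a[g]\bw)$ when $g$ has no pole at $y$. For $g=z^m$, combine this with \eqref{eqn:jacobi}. For $g=(z-x_i)^{-m}$, apply \eqref{eqn:jacobi} to each term of the expansion of $g$ at $\infty$, and then use the identity for $\lambda$. For $g=(z-y)^{-m}$, apply \eqref{eqn:jacobi} to $g$, and then use the identity for $\lambda$ on each term of the expansion of $g$ at $0$. In all cases only finitely many terms contribute to each power of $y$, so the sums may be rearranged.
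\end{proof}

\section{Growth of modules}

In this section we bound the graded dimension of any module from below, and that of a tensor product from above.

\subsection{A lower bound for characters}

The idea is to view a four-point function as a bilinear form on $V(\leq n)$. It is non-degenerate when the two vectors of $V$ are close together, while locality bounds its rank in terms of the module.

\begin{theorem}\label{thm:lower}
Let $M=\bigoplus_{n\in\frac12\NN}M(n)$ be a $\frac12\NN$-graded weak $V$-module with $M(0)\neq0$ and $\dim M(n)<\infty$. Then $\chi_M(q)\geq\chi_V(q)$ for $0<q<1$.
\end{theorem}
\begin{proof}
Fix $n\in\frac12\NN$. We first show that
\begin{equation}\label{eqn:half}
\dim V(\leq n)\leq2\dim M(\leq n).
\end{equation}
Choose $w\in M(0)$ and $w'\in M(0)^*$ of the same parity with $\langle w',w\rangle=1$. For $m\in\frac12\NN$, define bilinear forms $A_m$ on $V(\leq n)$ by
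\[
\langle w',Y(z_1^{L_0}u,z_1)Y(z_2^{L_0}v,z_2)w\rangle=\sum_mA_m(u,v)\,x^m,\qquad x=z_2/z_1.
\]
The form $A_m$ factors through $M(m)$, so its rank is at most $\dim M(m)$. It vanishes unless $|u|=|v|$, so $\widetilde A_m(u,v)=(-1)^{|u||v|}A_m(v,u)$ has the same rank.

For $u,v\in V(\leq n)$ we have $u_jv=0$ when $j\geq2n$. Locality therefore gives
\[
B(x):=(1-x)^{2n}\sum_mA_mx^m=(1-x)^{2n}\sum_m\widetilde A_mx^{-m}.
\]
So $B(x)$ involves only the powers $x^j$ with $0\leq j\leq2n$. For $j\leq n$, the coefficient of $x^j$ is a linear combination of the $A_m$ with $m\leq n$. For $j>n$, it is a linear combination of the $\widetilde A_m$ with $m<n$. Hence for each real $x>0$, the form $B(x)$ is a linear combination of the $A_m$ and $\widetilde A_m$ with $m\leq n$, and its rank is at most $2\dim M(\leq n)$.

We claim that $B(x)$ is non-degenerate for $x\neq1$ close to $1$. Put $\kappa(u,v)=(\vac,Y(u,1)v)$, and let $s=\wt u+\wt v$. If $s\in\ZZ$, then $u_jv=0$ for $j\geq s$ and $u_{s-1}v=\kappa(u,v)\vac$. So $(z_1-z_2)^s\langle w',Y(u,z_1)Y(v,z_2)w\rangle$ is a Laurent polynomial with value $\kappa(u,v)$ at $z_1=z_2=1$. If $s\notin\ZZ$, then $B(x)(u,v)$ and $\kappa(u,v)$ both vanish. In either case
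\[
\lim_{x\to1}\,(1-x)^{\wt u-n}(1-x)^{\wt v-n}B(x)(u,v)=\kappa(u,v).
\]
By \eqref{eqn:contra},
\[
\kappa(e^{L_1}e^{\pi iL_0}u,v)=(Y(u,1)\vac,v)=(u,e^{L_1}v).
\]
As $e^{L_1}$ and $e^{\pi iL_0}$ are invertible on $V(\leq n)$, the form $\kappa$ is non-degenerate there. This proves the claim, and \eqref{eqn:half} follows.

Multiplying \eqref{eqn:half} by $(1-q^{1/2})q^n$ and summing over $n$ gives $\chi_V(q)\leq2\chi_M(q)$. The same applies to the $V^{\otimes k}$-module $M^{\otimes k}$, so $\chi_V(q)^k\leq2\chi_M(q)^k$ for every $k\geq1$. Now take $k$th roots and let $k\to\infty$.
\end{proof}

We do not know that $\chi_M/\chi_V$ has a limit at $q=1$, and we do not need to. Fix a sequence $q_j\in(0,1)$ tending to $1$ and a non-principal ultrafilter $\mathcal U$ on $\NN$, and put
\[
d(M)=\lim_{\mathcal U}\frac{\chi_M(q_j)}{\chi_V(q_j)}\in[0,\infty].
\]
The degree function of a submodule or quotient of $M$ differs by a bounded amount from the one inherited from $M$, and bounded shifts do not affect the limit. Thus $d$ is additive on short exact sequences. By Theorem \ref{thm:lower},
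\begin{equation}\label{eqn:d1}
d(M)\geq1\qquad\text{for every module }M\neq0.
\end{equation}

\subsection{An upper bound for tensor products}\label{sec:upper}

Let $W$ be $C_1$-cofinite and let $N$ be simple. Place $W$ at $1$ and $N$ at $0$, so that $a[f]=a[f]_1+a[f]_0$ acts on $X=W\otimes N$ for $f\in\CC[z^{\pm1},(z-1)^{-1}]$. We assign to $a[f]$ the \emph{order} $\wt a-1-\deg f$. For $k\in\frac12\ZZ$, let $J_k\subset X$ be the sum of the subspaces
\[
a^1[f_1]\cdots a^s[f_s]X,\qquad s\geq0,
\]
for which the sum of the orders is greater than $k$. In particular $J_k=X$ for $k<0$. The following estimate goes back to \cite{Na,GK}.

\begin{lemma}\label{lem:NGK}
$X=F_W\otimes N(\leq k)+J_k$.
\end{lemma}
\begin{proof}
Let $X_p$ be the span of the vectors
\[
t=w\otimes a^1_{j_1}\cdots a^s_{j_s}v,\qquad v\in N(0),\quad\deg w+\sum_i\wt a^i\leq p.
\]
These spaces exhaust $X$ and vanish for $p<0$. We show that $t\in F_W\otimes N(\leq k)+J_k$ by induction on $p$, and for fixed $p$ by induction on $\deg w$.

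Suppose first that the second factor of $t$ has degree greater than $k$. We have $a[z^j]=1\otimes a_j+\sum_{i\geq0}\binom jia_i\otimes1$, and the last sum raises the filtration index by at most $\wt a-1$. Hence
\[
t\in\pm a^1[z^{j_1}]\cdots a^s[z^{j_s}](w\otimes v)+X_{p-1}\subset J_k+X_{p-1},
\]
and we are done. Otherwise, there is nothing to prove if $w\in F_W$, so we may assume $t=a_{-1}w_1\otimes v_1$ with $a\in V_+$. For $f=z^{-m}(z-1)^{-1}$ with $m$ large, $J_k$ contains
\[
a[f](w_1\otimes v_1)=t+\sum_{i\geq0}\binom{-m}{i+1}a_iw_1\otimes v_1\pm w_1\otimes a[f]_0v_1.
\]
All terms after $t$ lie in $X_p$ and have first factor of smaller degree than $a_{-1}w_1$.
\end{proof}

\begin{prop}\label{prop:upper}
If there is a surjective intertwining operator $\cY$ of type $\binom{T}{W\,N}$, then $d(T)\leq\nu(W)\,d(N)$.
\end{prop}
\begin{proof}
Let $I=\cY(\cdot,1)\cdot:X\to\overline T$. By \eqref{eqn:jacobi}, $I\circ a[f]=a[f]_\infty\circ I$, and $a[f]_\infty$ raises degree by at least the order of $a[f]$. So the composition of $I$ with the projection to $T(\leq k)$ kills $J_k$. Its image is stable under $L_0=\omega[z]_\infty$, hence graded, and so equals $T(\leq k)$ by surjectivity of $\cY$. Lemma \ref{lem:NGK} gives $\dim T(\leq k)\leq\nu(W)\dim N(\leq k)$ for all $k$, and therefore $\chi_T(q)\leq\nu(W)\chi_N(q)$.
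\end{proof}

\begin{cor}\label{cor:length}
A module $M$ with $d(M)<\infty$ has length at most $d(M)$. If $W$ is $C_1$-cofinite, then $d(W)=d(W')\leq\nu(W)$.
\end{cor}
\begin{proof}
The first claim follows from \eqref{eqn:d1} and additivity. For the second, apply Proposition \ref{prop:upper} with $N=V$ to the intertwining operator
\begin{equation}\label{eqn:skew}
\cY_W(w,y)a=(-1)^{|a||w|}e^{yL_{-1}}Y(a,-y)w
\end{equation}
of type $\binom{W}{W\,V}$.
\end{proof}

\section{Tensor categories of \texorpdfstring{$C_1$}{C1}-cofinite modules}

Corollary \ref{cor:length} does not say that the composition factors of a $C_1$-cofinite module are $C_1$-cofinite. In this section we prove that they are, under condition (1) of Theorem \ref{intro:main}.

\subsection{Non-vanishing of intertwining operators}

We keep the notation of Section \ref{sec:upper}. The first lemma is a version of the construction of tensor products in \cite{KL,HLZ}.

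\begin{lemma}\label{lem:T}
For each $k$ there are a module $T$ and a surjective intertwining operator $\cY$ of type $\binom{T}{W\,N}$ such that the kernel of $\cY(\cdot,1)\cdot:X\to\overline T$ is contained in $J_k$.
\end{lemma}
\begin{proof}
A functional in $J_k^\perp\subset X^*$ kills $a[f]X$ whenever $\deg f$ is sufficiently negative. Every $f$ differs from a truncation of its expansion at $\infty$ by such a function, so the functional satisfies the $P(1)$-compatibility condition. In the weak module of Theorem \ref{thm:quoted}(2), a mode of degree $m$ acts by a combination of transposes of operators $a[z^j]$ of order $-m$. It therefore maps $J_l^\perp$ into $J_{l+m}^\perp$ for every $l$. These spaces are finite dimensional by Lemma \ref{lem:NGK}, and they vanish for $l<0$. So $J_k^\perp$ is a finite sum of generalized $L_0$-eigenspaces, and it generates a module $H$ in our sense. Take $T=H'$ in Theorem \ref{thm:quoted}(2). The resulting $\cY$ is surjective because $H\to X^*$ is injective.
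\end{proof}

\begin{prop}\label{prop:faithful}
Let $W$ be $C_1$-cofinite, and let $U\subset W$ be a non-zero submodule. Let $N$ be a simple module such that $N$ and $N'$ are $C_1$-cofinite. Then there are a module $T$ and a surjective intertwining operator $\cY$ of type $\binom{T}{W\,N}$ such that $\cY(U,y)v\neq0$ for every non-zero $v\in N$.
\end{prop}
\begin{proof}
The vectors $v$ with $\cY(U,y)v=0$ form a submodule of $N$. By Lemma \ref{lem:T}, it is thus enough to find $u\in U$, $v\in N$, and $k$ with $u\otimes v\notin J_k$.

Let $K=\CC(y^{1/2})$, let $\cA\subset K$ be the local ring at $y^{1/2}=0$, and put
\[
\cN=\cN_{(y,0,1)}(W\otimes N\otimes N';W).
\]
For $\beta\in W'$, $v'\in N'$, and $t=w\otimes v\in X$, write
\[
\{\beta,t,v'\}=y^{\deg w+\deg v}[\beta\otimes w\otimes v\otimes v']\in\cN,
\]
and extend this $K$-linearly in each argument. Let $\cL$ be the $\cA$-span of these elements for $\beta\in W'$, $t\in X$, $v'\in N'$. For $a$ of weight $\Delta$, relation \eqref{eqn:ward} becomes
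\begin{equation}\label{eqn:scaled}
\{\beta\circ a[g]_\infty,t,v'\}=y^{1-\Delta}\{\beta,a[g(yz)]t,v'\}\pm\{\beta,t,a[g]_1v'\},
\end{equation}
where $a[g(yz)]$ is formed from the expansions of $g(yz)$ at $z=1$ and $z=0$.

\emph{Step 1: $\{\beta,J_k,v'\}\subset y^k\cL$.} For $f\in\CC[z^{\pm1},(z-1)^{-1}]$, the function $g(z)=y^{\deg f}f(z/y)$ has expansions at $1$ and $\infty$ with coefficients in $\cA$. If $a[f]$ has order $m$, then \eqref{eqn:scaled} gives
\begin{equation}\label{eqn:order}
\{\beta,a[f]t,v'\}=y^m\big(\{\beta\circ a[g]_\infty,t,v'\}\mp\{\beta,t,a[g]_1v'\}\big).
\end{equation}
Iterating this proves Step 1.

\emph{Step 2: $\cL$ is a finitely generated $\cA$-module.} By Corollary \ref{cor:length}, $W'$ is generated by $E=W'(\leq n)$ for some $n$. By the PBW theorem, $W'$ is spanned by vectors obtained from $E$ by transposes of modes $a_j$ with $a\in V_+$ and $j>\wt a-1$. So \eqref{eqn:scaled} for $g=z^j$ shows that $\cL$ is spanned by elements with $\beta\in E$.

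Now let $\beta\in E$ and $a\in V_+$. Apply \eqref{eqn:order} with $f=(z-1)^{-1}$ if $w=a_{-1}w_1$, and with $f=z^{-1}$ if $v=a_{-1}v_1$. If $v'=a_{-1}v_1'$, apply \eqref{eqn:scaled} with $g=z^j(z-1)^{-1}$, where $j=\lceil\Delta\rceil-1$. In this last case $\deg g<\Delta-1$, and
\[
y^{1-\Delta}g(yz)=y^{j+1-\Delta}\frac{z^j}{yz-1}
\]
is regular at $z=0,1$ with Taylor coefficients in $\cA$. In all three cases, $\{\beta,w\otimes v,v'\}$ becomes an $\cA$-linear combination of elements with first argument in $E$ and smaller $\deg w+\deg v+\deg v'$. Hence $\cL$ is spanned by $\{E,F_W\otimes F_N,F_{N'}\}$.

\emph{Step 3: conclusion.} Since $V\cong V'$, there is a non-zero intertwining operator of type $\binom{V}{N'\,N}$, and it is surjective because $V$ is simple. Its value at $1$ is a functional $\lambda$ on $\cN_{(0,1)}(N\otimes N';V)$, with $\lambda_0(v\otimes v')=\vac$ for some homogeneous $v$ and $v'$. Choose homogeneous $u\in U$ and $\beta\in W'$ with $\langle\beta,u\rangle=1$. For $\cY_W$ as in \eqref{eqn:skew}, the summand with $n=0$ in $(\cY_W*\lambda)[\beta\otimes u\otimes v\otimes v']$ is $\langle\beta,e^{yL_{-1}}u\rangle=1$. By Lemma \ref{lem:sew}, this class is non-zero over $\CC(y)$, and so $\{\beta,u\otimes v,v'\}\neq0$. Step 2 and Krull's intersection theorem give $\bigcap_ky^k\cL=0$. By Step 1, $u\otimes v\notin J_k$ for large $k$.
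\end{proof}

\subsection{Closure under contragredients}

\begin{theorem}\label{thm:closure}
Suppose that the contragredient of every simple $C_1$-cofinite module is $C_1$-cofinite. Then the contragredient of every $C_1$-cofinite module is $C_1$-cofinite.
\end{theorem}
\begin{proof}
Suppose $W$ is $C_1$-cofinite and $W'$ is not, and put $\nu=\nu(W)$. Since $W'$ has finite length, it has a largest $C_1$-cofinite submodule $Q$. Then $U=Q^\perp$ is a non-zero submodule of $W$.

For $r\geq1$, let $K_r=\CC(x_1,\dots,x_r)$ with indeterminates $x_i$. For a module $Z$, put
\[
b_r(Z)=\dim_{K_r}\cN_x(W^{\otimes r};Z),\qquad\rho_r=\sup_L\frac{b_r(L)}{d(L)},
\]
where $L$ runs over the simple $C_1$-cofinite modules. By Lemma \ref{lem:fg} and \eqref{eqn:d1},
\begin{equation}\label{eqn:exp}
\rho_r\leq\nu^r.
\end{equation}
Also $\rho_1>0$, because a simple quotient $\pi:W\to L$ gives a non-zero functional $[\beta\otimes w]\mapsto\langle\beta,e^{x_1L_{-1}}\pi(w)\rangle$. We will prove that
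\begin{equation}\label{eqn:fact}
\nu\,\rho_{r+1}\geq(r+1)\,\rho_r.
\end{equation}
This gives $\rho_r\geq r!\,\rho_1/\nu^{r-1}$, contradicting \eqref{eqn:exp}.

Fix $r$ and a simple $C_1$-cofinite module $N$, and put $b=b_r(N)$. By hypothesis $N'$ is $C_1$-cofinite, so we can choose $T$ and $\cY$ as in Proposition \ref{prop:faithful}.

\emph{Step 1: a tensor with some factor in $U$ vanishes in $\cN_x(W^{\otimes r};N)$.} First specialize the $x_i$ to distinct complex numbers. By Lemma \ref{lem:nahm}(2), $U_i^\perp=(W/U_i)'$ is a $C_1$-cofinite submodule of $W'$. So $U_i^\perp\subset Q$, that is, $U\subset U_i$. Our tensor thus vanishes in every closed fiber of the finitely generated $R$-module $\cN_R(W^{\otimes r};N)$. This module is free on a dense open set, so the tensor also vanishes over $K_r$.

\emph{Step 2: $b_{r+1}(T)\geq(r+1)b$.} Let $\cN=\cN_{(y,x)}(W\otimes W^{\otimes r};T)$, a vector space of dimension $b_{r+1}(T)$ over $K_r(y)$. Number the copies of $W$ by $0,\dots,r$, and let $\cN_i\subset\cN$ be spanned by the tensors whose $i$th factor lies in $U$. Choose a basis $\lambda^1,\dots,\lambda^b$ of the functionals on $\cN_x(W^{\otimes r};N)$. Lemma \ref{lem:sew} gives a $K_r(y)$-linear map
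\[
\mu=(\cY*\lambda^1,\dots,\cY*\lambda^b):\cN\longrightarrow\KK^b.
\]
By Step 1, $\mu$ kills $\cN_1,\dots,\cN_r$.

We claim that the $\KK$-span $S$ of $\mu(\cN_0)$ is all of $\KK^b$. Since $L_{-1}U\subset U$, the $L_{-1}$-derivative property gives $\partial_yS\subset S$. The vectors in the reduced row echelon basis of $S$ therefore have zero derivative, so their entries lie in $K_r$. If $S\neq\KK^b$, there is thus a non-zero $K_r$-linear combination $\lambda$ of the $\lambda^j$ such that $\cY*\lambda$ kills $\cN_0$. Separating powers of $y$, we get $\cY(U,y)\lambda_n(\bw)=0$ for all $n$ and $\bw$. Expanding a non-zero $\lambda_n(\bw)\in K_r\otimes N$ in a $\CC$-basis of $K_r$, we find a non-zero $v\in N$ with $\cY(U,y)v=0$. This contradicts the choice of $\cY$ and proves the claim.

It follows that the image of $\cN_0$ in $\cN/\sum_{j\neq0}\cN_j$ has dimension at least $b$. Simultaneous permutations of the points and the tensor factors act semilinearly on $\cN$ and permute the $\cN_i$. So for each $i$, the image of $\cN_i$ in $\cN/\sum_{j\neq i}\cN_j$ has dimension at least $b$. Each of the $r+1$ steps in the filtration $0\subset\cN_0\subset\cN_0+\cN_1\subset\cdots$ thus raises dimension by at least $b$.

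\emph{Step 3: $b_{r+1}(T)\leq\nu\,\rho_{r+1}\,d(N)$.} By Proposition \ref{prop:upper} and Corollary \ref{cor:length}, $d(T)\leq\nu\,d(N)<\infty$ and $T$ has finite length. Let $L^1,\dots,L^s$ be its composition factors. If $b_{r+1}(L^j)\neq0$, then the coinvariants are non-zero at complex points too, so $L^j$ is $C_1$-cofinite by Lemma \ref{lem:nahm}(1). Hence $b_{r+1}(L^j)\leq\rho_{r+1}d(L^j)$ for every $j$. Since coinvariants are right exact and $d$ is additive,
\[
b_{r+1}(T)\leq\sum_jb_{r+1}(L^j)\leq\rho_{r+1}\,d(T)\leq\nu\,\rho_{r+1}\,d(N).
\]

Steps 2 and 3 give $(r+1)b_r(N)/d(N)\leq\nu\rho_{r+1}$. Taking the supremum over $N$ proves \eqref{eqn:fact}.
\end{proof}

\subsection{Rigidity}

We can now prove the general theorem.

\begin{theorem}\label{thm:main}
Under Assumption \ref{assum}, the following are equivalent:
\begin{enumerate}
\item The contragredient of every simple $C_1$-cofinite module is $C_1$-cofinite.
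\item $\cC_1(V)$ is closed under contragredients and submodules.
\item The tensor product of \cite{HLZ} makes $\cC_1(V)$ a locally finite abelian rigid braided tensor category.
\end{enumerate}
When they hold, duals are given by contragredients, and $\cC_1(V)$ is the category of finite-length modules with $C_1$-cofinite composition factors.
\end{theorem}
\begin{proof}
Assume (1). Theorem \ref{thm:closure} gives closure under contragredients. A submodule of $W$ is the contragredient of a quotient of $W'$, so (2) holds.

Assume (2). The description of $\cC_1(V)$ and its local finiteness follow from Corollary \ref{cor:length} and closure under extensions. By Theorem \ref{thm:quoted}(3), $\cC_1(V)$ is an abelian braided tensor category. Since $V\cong V'$, the symmetries of intertwining operators give natural isomorphisms $\Hom(W_1\boxtimes W_2,V)\cong\Hom(W_1,W_2')$; see \cite{ALSW}. So $\cC_1(V)$ is an r-category with simple unit, whose duality functor is the contragredient. By Theorem \ref{thm:quoted}(1) and Corollary \ref{cor:length}, $W^{\boxtimes r}$ has length at most $\nu(W)^r$. Hence $\dim\End(W^{\boxtimes r})\leq\nu(W)^{2r}$, which is less than $r!$ for large $r$. If $V$ is $\ZZ$-graded, rigidity now follows from \cite[Theorem 1.1]{Mc}. In general $e^{2\pi iL_0}$ need not be a module map, so we use Proposition \ref{prop:rigid}, a version of that theorem which needs no pivotal structure.

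Finally, assume (3), and let $N$ be simple and $C_1$-cofinite with dual $N^*$ in $\cC_1(V)$. The evaluation induces a non-zero map $N^*\to N'$, so $N'$ is a quotient of $N^*$. This gives (1).
\end{proof}

\section{Tensor categories for affine \texorpdfstring{$W$}{W}-algebras}

In this section we verify condition (1) of Theorem \ref{thm:main} for the algebras of Theorem \ref{intro:W}. Automorphisms fix the conformal vector, and $\gamma^*N$ denotes the module on which $a$ acts as $\gamma(a)$ acts on $N$. Clearly $\nu(\gamma^*N)=\nu(N)$.

We use two standard facts. First, a simple $\frac12\NN$-graded $V$ with $V_{(0)}=\CC\vac$ and $L_1V_{(1)}=0$ is self-contragredient, since $V'_{[0]}$ is then spanned by a vacuum-like vector \cite{Li}. Second, a simple module $N$ is determined by the simple module $N(0)$ for the untwisted Zhu algebra $A(V)$ \cite{Zh,DSK}. The operator $\tau=e^{L_1}e^{\pi iL_0}$ induces an anti-automorphism of $A(V)$, and by \eqref{eqn:contra}, $[a]$ acts on $N'(0)$ as the transpose of $\tau[a]$.

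\subsection{\texorpdfstring{$W$}{W}-algebras of simple Lie algebras}

Let $\fg$ be a simple Lie algebra and $k\neq-h^\vee$. Include $f$ in an $\mathfrak{sl}_2$-triple $(e,2x,f)$, taken to be zero if $f=0$. Let $\fg=\bigoplus_{j\in\frac12\ZZ}\fg_j$ be the eigenspace decomposition for $\mathrm{ad}\,x$. The universal $W$-algebra $\cW^k(\fg,f)$ is the cohomology of a complex $C=V^k(\fg)\otimes\mathcal F$, where $\mathcal F$ is a free field superalgebra \cite{KRW}. Its conformal vector is the sum of the Sugawara vector, $\partial x$, and a conformal vector of $\mathcal F$. Automorphisms of $\fg$ that fix the triple act on $C$, on $\cW^k(\fg,f)$, and on the simple quotient $\cW_k(\fg,f)$.

By \cite{KW}, $\cW^k(\fg,f)$ is strongly generated by finitely many fields of positive weight, and for the Dynkin grading its weight one fields are primary. Thus $\cW_k(\fg,f)$ satisfies Assumption \ref{assum}. The same is true for basic classical Lie superalgebras.

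The subalgebra $\fk=\bigoplus_{j\in\ZZ}\fg_j$ is reductive, and it contains the triple and a Cartan subalgebra $\fh\ni x$ of $\fg$. Let $G\subset\mathrm{Aut}(\fg)$ be the connected subgroup with Lie algebra $\fk$, and let $G^\natural\subset G$ be the centralizer of the triple. We need the following description of the Zhu algebra, due to De Sole and Kac when $\fk=\fg$ and to Genra in general.

\begin{theorem}[\cite{DSK}, {\cite[Theorems B--D]{Ge}}]\label{thm:zhu}
With the above conformal vector, $A(V^k(\fg))\cong U(\fk)$, generated by the classes of the elements of $\fk$. The complex $A(C)\cong U(\fk)\otimes\mathrm{Cl}$ is the finite BRST complex of $(\fk,f)$, where $\mathrm{Cl}$ is a Clifford algebra. The natural map from $A(\cW^k(\fg,f))$ to the finite $W$-algebra $H^0(A(C))=U(\fk,f)$ is an isomorphism.
\end{theorem}

For a two-sided ideal $I\subset U(\fk)$, let $I_\dagger\subset U(\fk,f)$ be the image of $H^0(I\otimes\mathrm{Cl})$. This is the BRST description of Losev's map on ideals; see \cite{Ar} and \cite[Section 4]{AvE}. The next theorem is usually stated for semisimple Lie algebras. The center of $\fk$ only contributes a polynomial tensor factor to $U(\fk)$ and $U(\fk,f)$.

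\begin{theorem}[\cite{Lo1,Lo2}]\label{thm:losev}
Every finite-dimensional simple $U(\fk,f)$-module is annihilated by $I_\dagger$ for some primitive ideal $I\subset U(\fk)$ with associated variety $\overline{G\cdot f}$. For each such $I$, the group $G^\natural$ acts transitively on the isomorphism classes of simple $U(\fk,f)/I_\dagger$-modules.
\end{theorem}

\begin{prop}\label{prop:twist}
For every simple $\cW^k(\fg,f)$-module $N$, there is an automorphism $\gamma$ of $\fg$ fixing the triple such that $N'\cong\gamma^*N$.
\end{prop}
\begin{proof}
Let $\theta_0$ be a Chevalley involution of $\fg$ acting as $-1$ on $\fh$; it preserves $\fk$. The triples $\theta_0(e,2x,f)$ and $(f,-2x,e)$ in $\fk$ have the same neutral element, so they are $G$-conjugate by Mal'cev's theorem. The second is $G$-conjugate to $(e,2x,f)$. Hence some $\theta\in G\theta_0$ fixes the triple.

The operator $L_1$ is locally nilpotent on $V^k(\fg)$ and on $\mathcal F$. So $\tau$ is defined on $C$, commutes with $\theta$ and with the differential, and acts on $A(C)=U(\fk)\otimes\mathrm{Cl}$ as $\tau_1\otimes\tau_2$, where $\tau_1$ is an anti-automorphism of $U(\fk)$. An element $u\in\fg_j$ has conformal weight $1-j$, and $L_1u=-2k(x|u)\vac$. Thus for $u\in\fk$,
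\[
\tau_1(u)=-e^{-\pi i\,\mathrm{ad}\,x}u+c(u)
\]
with $c(u)\in\CC$. The function $c$ vanishes on $[\fk,\fk]$ because $\tau_1$ is an anti-automorphism. It vanishes on the center of $\fk$, whose elements $u$ we identify with their classes $[u]$, because the center is orthogonal to $x\in[\fk,\fk]$.

So up to an element of $G$, the map $\theta\tau_1$ is the anti-automorphism of $U(\fk)$ extending $-\theta_0$. This is the identity on $\fh$ and exchanges opposite root spaces. It preserves the annihilator of each simple highest-weight module, since such a module has a non-degenerate contravariant form. By Duflo's theorem \cite{Du}, every primitive ideal $I$ is such an annihilator. As $G$ preserves all two-sided ideals, $\theta\tau_1(I)=I$. Therefore $\theta\tau(I_\dagger)=I_\dagger$.

Now choose $I$ as in Theorem \ref{thm:losev} so that $I_\dagger$ annihilates $N(0)$. An element $[a]$ acts on $(\theta^*N')(0)$ as the transpose of $\tau\theta[a]$, so $I_\dagger$ annihilates this module as well. By Theorem \ref{thm:losev}, $\theta^*N'\cong\gamma_1^*N$ for some $\gamma_1\in G^\natural$, and we take $\gamma=\gamma_1\theta^{-1}$.
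\end{proof}

\begin{theorem}\label{thm:W}
For every simple Lie algebra $\fg$, nilpotent $f\in\fg$, and $k\neq-h^\vee$, the category $\cC_1(\cW_k(\fg,f))$ is a locally finite abelian rigid braided tensor category.
\end{theorem}
\begin{proof}
A simple $\cW_k(\fg,f)$-module $N$ is a simple $\cW^k(\fg,f)$-module, and $C_1(N)$ is the same for both algebras. So $\nu(N')=\nu(N)$ by Proposition \ref{prop:twist}, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{Superalgebras and quotients of \texorpdfstring{$W_\infty$}{W-infinity}}

In the remaining cases the Zhu algebra is simple enough to treat directly. The minimal $W$-superalgebras include the $N=1$, $N=2$, and small $N=4$ superconformal algebras \cite{KW}.

\begin{theorem}\label{thm:super}
The category $\cC_1(V)$ is a locally finite abelian rigid braided tensor category in each of the following cases:
\begin{enumerate}
\item $V=L_k(\fg)$, where $\fg$ is a basic classical simple Lie superalgebra and $k\neq-h^\vee$. Here $\cC_1(V)$ consists of all finitely generated modules.
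\item $V=\cW_k(\fg,f)$, where $\fg$ and $k$ are as in \textup{(1)} and $f$ is minimal, in the sense that $\fg=\bigoplus_{|j|\leq1}\fg_j$ with $\fg_{-1}=\CC f$.
\item $V$ is the simple quotient of the algebra $\cW(c,\lambda)$ of \cite{Lin}, for $c,\lambda\in\CC$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Assumption \ref{assum} holds since $V$ is strongly generated by the primary weight one space $\fg$. A finitely generated module $W$ equals $U(t^{-1}\fg[t^{-1}])\,W(\leq n)$ for some $n$, so it is $C_1$-cofinite. In particular, all simple modules are $C_1$-cofinite, and Theorem \ref{thm:main} applies.

(2) Let $\fg^\natural$ be the centralizer of the triple and $\fh^\natural=\fh\cap\fg^\natural$. By \cite{KW}, $V$ is strongly generated by the conformal vector, currents for $\fg^\natural$, and fields of weight $\frac32$. The last of these have no zero modes. So for simple $N$, the space $N(0)$ is a finite-dimensional simple $\fg^\natural$-module on which $L_0$ is a scalar, and these data determine $N$. Since $\fh^\natural$ is its own centralizer in $\fg^\natural$, the module $N(0)$ is a highest-weight module, determined up to parity by its set of $\fh^\natural$-weights.

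The superalgebra $\fg$ has an automorphism acting as $-1$ on $\fh$. It preserves the invariant form and the subalgebra spanned by the triple. Composing it with an element of the corresponding $SL_2$, we get an automorphism $\theta$ which fixes the triple and is $-1$ on $\fh^\natural$. Then $N'(0)$ and $(\theta^*N)(0)$ have the same $\fh^\natural$-weights and conformal weight. So $N'\cong\theta^*N$ up to parity, and Theorem \ref{thm:main} applies.

(3) By \cite{Lin}, $\cW(c,\lambda)$ is strongly generated by one field $W^i$ of each integer weight $i\geq2$, has an automorphism $\theta$ with $\theta W^i=(-1)^iW^i$, and has a commutative Zhu algebra. Thus $V_{(1)}=0$ and $\chi_V(q)\leq\prod_{n\geq2}(1-q^n)^{1-n}$, so Assumption \ref{assum} holds. Let $\widehat W^i\in V$ be the quasi-primary component of $W^i$, as in the proof of Lemma \ref{lem:qp}. Since $[L_{-1}a]=-(\wt a)[a]$, induction on weight shows that the classes $[\widehat W^i]$ generate $A(V)$. Both $\tau$ and $\theta$ multiply $\widehat W^i$ by $(-1)^i$, so they agree on the commutative algebra $A(V)$. Hence $N'\cong\theta^*N$ for every simple $N$, and Theorem \ref{thm:main} applies.
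\end{proof}

\appendix
\section{Rigidity without a pivotal structure}

An \emph{r-category} \cite{BD} is a monoidal category with an anti-equivalence $D$ and natural isomorphisms $\Hom(X\otimes Y,\vac)\cong\Hom(X,DY)$. We write $e_Y:DY\otimes Y\to\vac$ for the evaluation. For pivotal categories, the following is \cite[Theorem 1.1]{Mc}. Many $W$-algebras have even fields of half-integer weight, so we check that the method of \cite{EP,Mc} works without that hypothesis.

\begin{prop}\label{prop:rigid}
Let $\cC$ be a $\CC$-linear abelian braided r-category with simple unit. Suppose that for every object $W$ there is an $r\geq1$ with $\dim\End(W^{\otimes r})<r!$. Then $\cC$ is rigid, with duals given by $D$.
\end{prop}
\begin{proof}
The functor $-\otimes W$ has a right adjoint $[W,-]$, with $[W,DY]=D(W\otimes Y)$. In particular, $\otimes$ is right exact. Let $c_Z:Z\otimes DW\to[W,Z]$ be adjoint to $\id_Z\otimes e_W$. By \cite[Corollary 3.6]{BD}, it suffices to show that all these maps are isomorphisms. We may assume $W\neq0$.

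Let $\iota:\vac\to[W,W]$ be adjoint to the identity, and let $\pi$ be the cokernel of $c_W$. We first show that $\pi\iota=0$. If not, then $\pi\iota$ is injective. Put $N=W^{\otimes r}$. For $\varphi\in\End(N\otimes W)$, let $\Phi(\varphi):DN\otimes N\to[W,W]$ be adjoint to $(e_N\otimes\id)(\id\otimes\varphi)$. For $0\neq g\in\End(N)$,
\begin{equation}\label{eqn:A1}
\pi\Phi(g\otimes\id_W)=\pi\iota\,e_N(\id\otimes g)\neq0.
\end{equation}
On the other hand, for any $p:X\otimes W\to\vac$, naturality of the braiding $\cR$ gives
\[
(p\otimes\id_W)(\id_X\otimes\cR_{W,W}^{-1})=(\id_W\otimes p)(\cR_{X,W}\otimes\id_W),
\]
and similarly for the reversed braiding. The adjoint of the right side factors through $c_W$. Hence for $g_1,g_2\in\End(N)$,
\begin{equation}\label{eqn:A2}
\pi\Phi\big((g_1\otimes\id_W)(\id\otimes\cR_{W,W}^{\pm1})(g_2\otimes\id_W)\big)=0.
\end{equation}

Let $s_1,\dots,s_r$ be the braid generators acting on $W^{\otimes(r+1)}$, and put $\sigma_i=s_r\cdots s_i$ and $\sigma_{r+1}=\id$. For $j<i$, the braid relations give $\sigma_j\sigma_i^{-1}=s_{i-1}^{-1}\cdots s_{r-1}^{-1}\,s_r\,s_{r-1}\cdots s_j$. So for $j\neq i$, the braid $\sigma_j\sigma_i^{-1}$ has the form appearing in \eqref{eqn:A2}. Suppose $\sum_j(g_j\otimes\id_W)\sigma_j=0$. Multiplying by $\sigma_i^{-1}$ and applying $\pi\Phi$, we get $g_i=0$ from \eqref{eqn:A1} and \eqref{eqn:A2}. Thus $\dim\End(W^{\otimes(r+1)})\geq(r+1)\dim\End(W^{\otimes r})$ for all $r$, contrary to the hypothesis.

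So $\iota$ factors through the image of $c_W$. The composition map $[W,Z]\otimes[W,W]\to[W,Z]$ gives the identity when precomposed with $\id\otimes\iota$, and it factors through $c_Z$ when precomposed with $\id\otimes c_W$. By right exactness, $c_Z$ is surjective.

We have shown that $c_{DY}:DY\otimes DW\to D(W\otimes Y)$ is surjective for all $W$ and $Y$. The category $\cC$ with the opposite tensor product satisfies the same hypotheses, with duality $D^{-1}$. The corresponding map $W\otimes Y\to D^{-1}(DY\otimes DW)$ is therefore surjective. The two maps are adjoint to the same pairing $DY\otimes DW\otimes W\otimes Y\to\vac$, so the second is $D^{-1}(c_{DY})$. Hence $c_{DY}$ is also injective.
\end{proof}

\begin{thebibliography}{CJORY}

\bibitem[ALSW]{ALSW} R. Allen, S. Lentner, C. Schweigert, and S. Wood, Duality structures for module categories of vertex operator algebras and the Feigin Fuchs boson, arXiv:2107.05718.

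\bibitem[Ar]{Ar} T. Arakawa, Rationality of $W$-algebras: principal nilpotent cases, \emph{Ann. of Math.} \textbf{182} (2015).

\bibitem[AvE]{AvE} T. Arakawa and J. van Ekeren, Rationality and fusion rules of exceptional $W$-algebras, arXiv:1905.11473.

\bibitem[Be]{Be} I. N. Bernstein, The analytic continuation of generalized functions with respect to a parameter, \emph{Funct. Anal. Appl.} \textbf{6} (1972).

\bibitem[BD]{BD} M. Boyarchenko and V. Drinfeld, A duality formalism in the spirit of Grothendieck and Verdier, \emph{Quantum Topol.} \textbf{4} (2013).

\bibitem[CDN]{CDN} T. Creutzig, G. Dhillon, and S. Nakatsuka, The Kazhdan--Lusztig category of $W$-algebras of simply-laced Lie algebras at irrational levels, arXiv:2603.04667.

\bibitem[CJORY]{CJORY} T. Creutzig, C. Jiang, F. Orosz Hunziker, D. Ridout, and J. Yang, Tensor categories arising from the Virasoro algebra, \emph{Adv. Math.} \textbf{380} (2021).

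\bibitem[CMOY]{CMOY} T. Creutzig, R. McRae, F. Orosz Hunziker, and J. Yang, $N=1$ super Virasoro tensor categories, arXiv:2412.18127.

\bibitem[CMY]{CMY} T. Creutzig, R. McRae, and J. Yang, The Kazhdan--Lusztig category of $\mathfrak{osp}_{1|2n}$ at irrational levels, arXiv:2609.28094.

\bibitem[CY]{CY} T. Creutzig and J. Yang, Tensor categories of affine Lie algebras beyond admissible levels, \emph{Math. Ann.} \textbf{380} (2021).

\bibitem[DSK]{DSK} A. De Sole and V. Kac, Finite vs affine $W$-algebras, \emph{Jpn. J. Math.} \textbf{1} (2006).

\bibitem[DJX]{DJX} C. Dong, X. Jiao, and F. Xu, Quantum dimensions and quantum Galois theory, \emph{Trans. Amer. Math. Soc.} \textbf{365} (2013).

\bibitem[Du]{Du} M. Duflo, Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple, \emph{Ann. of Math.} \textbf{105} (1977).

\bibitem[EP]{EP} P. Etingof and D. Penneys, Rigidity of non-negligible objects of moderate growth in braided categories, arXiv:2412.17681.

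\bibitem[GK]{GK} M. Gaberdiel and H. Kausch, Indecomposable fusion products, \emph{Nuclear Phys. B} \textbf{477} (1996).

\bibitem[Ge]{Ge} N. Genra, Twisted Zhu algebras, arXiv:2409.09656.

\bibitem[H1]{H1} Y.-Z. Huang, Differential equations and intertwining operators, \emph{Commun. Contemp. Math.} \textbf{7} (2005).

\bibitem[H2]{H2} Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, \emph{Commun. Contemp. Math.} \textbf{10} (2008).

\bibitem[H3]{H3} Y.-Z. Huang, $C_1$-cofiniteness and vertex tensor categories, arXiv:2509.20737.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky, and L. Zhang, Logarithmic tensor category theory for generalized modules for a conformal vertex algebra, I--VIII, arXiv:1012.4193 and sequels.

\bibitem[KRW]{KRW} V. Kac, S.-S. Roan, and M. Wakimoto, Quantum reduction for affine superalgebras, \emph{Comm. Math. Phys.} \textbf{241} (2003).

\bibitem[KW]{KW} V. Kac and M. Wakimoto, Quantum reduction and representation theory of superconformal algebras, \emph{Adv. Math.} \textbf{185} (2004).

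\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Tensor structures arising from affine Lie algebras, I--IV, \emph{J. Amer. Math. Soc.} \textbf{6} (1993) and \textbf{7} (1994).

\bibitem[Li]{Li} Haisheng Li, Symmetric invariant bilinear forms on vertex operator algebras, \emph{J. Pure Appl. Algebra} \textbf{96} (1994).

\bibitem[LW]{LW} Huaimin Li and Q. Wang, Ordinary modules for affine vertex operator superalgebras, arXiv:2610.01774.

\bibitem[Lin]{Lin} A. Linshaw, Universal two-parameter $\cW_\infty$-algebra and vertex algebras of type $\cW(2,3,\dots,N)$, \emph{Compos. Math.} \textbf{157} (2021).

\bibitem[Lo1]{Lo1} I. Losev, Quantized symplectic actions and $W$-algebras, \emph{J. Amer. Math. Soc.} \textbf{23} (2010).

\bibitem[Lo2]{Lo2} I. Losev, Finite-dimensional representations of $W$-algebras, \emph{Duke Math. J.} \textbf{159} (2011).

\bibitem[Mc]{Mc} R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.

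\bibitem[Mi]{Mi} M. Miyamoto, $C_1$-cofiniteness and fusion products for vertex operator algebras, in \emph{Conformal Field Theories and Tensor Categories}, Springer, 2014.

\bibitem[Na]{Na} W. Nahm, Quasi-rational fusion products, \emph{Internat. J. Modern Phys. B} \textbf{8} (1994).

\bibitem[Zh]{Zh} Y. Zhu, Modular invariance of characters of vertex operator algebras, \emph{J. Amer. Math. Soc.} \textbf{9} (1996).

\end{thebibliography}

\end{document}
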